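# An Index Theorem for Electrostatic Solitary Waves and Applications to Uniqueness for the Schrödinger–Poisson and Klein–Gordon–Maxwell Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the positive radial solutions of the repulsive Schrödinger–Poisson system and of the electrostatic Klein–Gordon–Maxwell system in $\mathbb R^3$, with nonlinearity $u^p$. Their radial linearization is a Morse–Sturm system for a Lorentzian metric, and its index form has infinite index. We restrict this form to the variations that satisfy the linearized Gauss law. For $5/2\le p<5$ we show that the restriction has index one, and that its kernel consists of the infinitesimal translations. It follows that each system has exactly one positive radial solution for every value of the charge and every positive mass gap, and that this solution is nondegenerate.

## 1. Introduction

This paper deals with the uniqueness and the nondegeneracy of the positive radial solutions of
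$$
\begin{cases}-\Delta u+(\lambda+2a\phi-b\phi^2)\,u=u^p,\\ -\Delta\phi=(a-b\phi)\,u^2,\end{cases}\qquad\text{in }\mathbb R^3, \tag{1.1}
$$
where $\lambda>0$ and $a,b\ge0$. The system describes a charged standing wave $u$ in equilibrium with its own electric potential $\phi$. For $b=0$ it is the repulsive Schrödinger–Poisson system. For $\lambda=m^2-\omega^2$, $a=e\omega$ and $b=e^2$ it is the Klein–Gordon–Maxwell system.

Existence has been studied extensively. Benci and Fortunato [3] found radial Klein–Gordon–Maxwell waves for $3<p<5$, and D'Aprile and Mugnai [6] treated both systems for $3\le p<5$; see also [1]. For $b=0$, Ruiz [18] obtained a positive radial solution for all $2<p<5$ and all charges. He also showed that for $1<p<2$ and small charge there are at least two.

Much less is known about uniqueness. For $a=0$ it is Kwong's theorem [12]. For $a>0$, the results known to us are perturbative: they need a small charge or a small mass, and compare the solution with Kwong's [5, 9, 16]. When the interaction is *attractive*, nonperturbative theorems go back to Lieb [15] and Lenzmann [14], and they have recently been extended to Choquard equations and quadratic systems [4, 7, 21]. In the repulsive case three obstacles appear:

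- the action is unbounded from above and from below, and its critical points have infinite Morse index;
- the system is not cooperative, so the usual comparison and Perron–Frobenius arguments do not apply;
- the potential seen by $u$ is decreasing and is not known in advance, so the hypotheses of the scalar uniqueness theorems cannot be read off from the equation.

Our approach is suggested by the index theorem of Giannoni, Masiello, Piccione and Tausk [10]. They consider a Morse–Sturm system $X''=RX$, with $R$ symmetric for a Lorentzian metric, together with a timelike field $Y$. The variations that satisfy the linearized conservation law of $Y$ form a space $\mathcal K$, which is orthogonal, for the index form, to the multiples of $Y$. On $\mathcal K$ the index form keeps its kernel and becomes a compact perturbation of a positive form. Its index is then finite, is governed by an oscillation theorem, and can be used to count critical points.

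A radial solution of (1.1) is a trajectory in the Minkowski plane with metric $du^2-d\phi^2$. The field $Y=\partial_\phi$ is a timelike Killing field, and the balance law of its momentum is Gauss's law. We carry out the programme of [10] in this setting.

The main results (Theorems 5.2 and 6.3) are the following. **If $5/2\le p<5$, then for all $\lambda>0$ and $a,b\ge0$ the system (1.1) has exactly one radial solution with $u>0$. On $\mathcal K$ its index form has index one, and its kernel is spanned by the three translations.** This settles the radial uniqueness problem in the whole range of exponents of [3], and also in the cubic case. We do not settle the range $2\le p<5/2$, and we do not claim that all positive solutions are radial.

On $\mathcal K$, the index form dominates the scalar form obtained by freezing the potential. We control the latter by a Pohozaev function due to Kwong and Li [13] and to Kabeya and Tanaka [11]; see also [19]. The new step is Proposition 3.2: Gauss's law forces *every* self-consistent potential to satisfy the crossing condition that this function requires. The elimination of $\phi$ goes back to Benci and Fortunato [3]. The continuation in Section 5 follows the scheme of Frank and Lenzmann [8]. Nonradial variations are handled in Section 6, by two differential inequalities that persist along the curve of solutions.

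## 2. The Action Functional and the Constraint Space

From now on $5/2\le p<5$, $\lambda>0$ and $b\ge0$ are fixed, and $a\ge0$. We set
$$n=p-1\ge\tfrac32,\qquad c=\frac{5-p}{p+1}\le\tfrac57 .$$
Let $\mathcal H=H^1(\mathbb R^3)\times D^{1,2}(\mathbb R^3)$. The subscript "rad" denotes the radial elements of a space. The action
$$
f_a(u,\phi)=\int_{\mathbb R^3}\Big[\tfrac12|\nabla u|^2-\tfrac12|\nabla\phi|^2+\tfrac12(\lambda+2a\phi-b\phi^2)u^2-\frac{u_+^{p+1}}{p+1}\Big]dx
$$
is of class $C^2$ on $\mathcal H$. By a *solution* we mean a critical point $z=(u,\phi)\in\mathcal H_{\rm rad}$ with $u\neq0$. We write
$$\Omega=a-b\phi,\qquad W=\lambda+2a\phi-b\phi^2=\lambda+(a+\Omega)\phi .$$

**Lemma 2.1.** *Every solution is smooth and satisfies*
$$u>0,\qquad \phi\ge0,\qquad 0\le\Omega\le a,\qquad W\ge\lambda+2\Omega\phi,\qquad W\ge a\phi.$$
*The functions $u,u'$ decay exponentially, $u'<0$ for large $r$, and $\phi\to0$. The functions $\Omega$ and $r^2|\phi'|$ are nondecreasing and bounded.*

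*Proof.* Test the second equation with $\min(\phi,0)$ and, if $b>0$, with $(\phi-a/b)_+$. This gives $\phi\ge0$ and $\Omega\ge0$, hence the bounds on $W$. Testing the first equation with $\min(u,0)$ gives $u\ge0$.

Since $p<5$, elliptic regularity and the strong maximum principle show that $u$ is positive and that $u,\phi$ are smooth. Both tend to zero because they are radial. Exponential decay follows by comparison, since $W\ge\lambda$. For large $r$ we have $\Delta u>0$, so $r^2u'$ increases to $0$. Finally, $r^2\phi'=-\int_0^r s^2\Omega u^2ds$. ∎

The same standard estimates show that if a sequence of solutions converges in $\mathcal H$, and the parameters $a$ converge, then the convergence holds in $C^2_{\rm loc}$ and the exponential decay of $u$ is uniform.

Fix a solution. For $X=(v,\chi)\in\mathcal H$ put
$$
I_0(v)=\int|\nabla v|^2+(W-pu^{n})v^2,\qquad \|\chi\|_*^2=\int|\nabla\chi|^2+bu^2\chi^2 .
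$$
The *index form*, that is, the second variation of $f_a$, is
$$I(X,X)=I_0(v)+4\int\Omega u\,v\chi-\|\chi\|_*^2 .$$
A radial element $X$ of its kernel satisfies the Morse–Sturm system
$$
(rX)''=R\,(rX),\qquad R=\begin{pmatrix}W-pu^n&2\Omega u\\-2\Omega u&bu^2\end{pmatrix},
$$
and $R$ is symmetric for the metric $\mathrm{diag}(1,-1)$. We introduce the multiples of $Y=\partial_\phi$ and the space defined by the linearized Gauss law:
$$
\mathcal S=\{(0,\chi)\in\mathcal H\},\qquad \mathcal K=\{(v,\chi)\in\mathcal H:\ -\Delta\chi+bu^2\chi=2\Omega u v\}.
$$
The next statement is the counterpart of the splitting in [10, Section 4].

**Proposition 2.2.** *The sum $\mathcal H=\mathcal K\oplus\mathcal S$ is topological and $I$-orthogonal. On $\mathcal S$ the form $I$ is represented by a negative isomorphism. On $\mathcal K$,*
$$I(X,X)=I_0(v)+\|\chi\|_*^2, \tag{2.1}$$
*and $I$ is represented by a compact perturbation of a positive isomorphism. Moreover $\mathrm{Ker}(I)=\mathrm{Ker}(I|_{\mathcal K})$. The same holds in $\mathcal H_{\rm rad}$.*

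*Proof.* The norm $\|\cdot\|_*$ is an equivalent Hilbert norm on $D^{1,2}$, and $\Omega uv\in L^{6/5}$. By Riesz's theorem, $\mathcal K$ is the graph of a bounded linear map $v\mapsto\chi$. Since
$$I\big((v,\chi),(0,\eta)\big)=2\int\Omega uv\eta-\langle\chi,\eta\rangle_*,$$
the space $\mathcal K$ is the $I$-orthogonal complement of $\mathcal S$. Taking $\eta=\chi$ gives (2.1). The term $p\int u^nv^2$ is compact because $u\to0$ at infinity, and the remaining terms of (2.1) define an equivalent norm on $\mathcal K$. The equality of the kernels follows from the splitting. ∎

## 3. The Radial System and the Scalar Index Form

In this section we study $I_0$ on radial functions. A dot denotes the operator $r\,\frac{d}{dr}$. The potential $W$ is superharmonic, because
$$\sigma:=-\Delta W=\sigma_1+\sigma_2,\qquad \sigma_1=2\Omega^2u^2,\quad \sigma_2=2b\,\phi'^2 .$$
We use the dimensionless quantities
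$$
\theta=-\frac{ru'}{u},\quad A=r^2u^n,\quad V=r^2W,\quad C=-r^3W',\quad T=V-C,\quad S=r^4\sigma .
$$
Since $(r^2W')'=-r^2\sigma$, $(rW)''=-r\sigma$ and $(rW)'\to\lambda$ at infinity,
$$
C=r^4\int_0^1x^2\sigma(xr)\,dx\ge0,\qquad T=\lambda r^2+r^4\int_1^\infty x\,\sigma(xr)\,dx>0. \tag{3.1}
$$
In particular $W$ is nonincreasing. The equations become
$$
\dot\theta=\theta^2-\theta+A-V,\quad \dot A=(2-n\theta)A,\quad \dot V=2V-C,\quad \dot C=C+S,\quad \dot T=2T-S. \tag{3.2}
$$
For $0<s\le1$ define
$$P_s=\theta^2-(2-s)\theta+\tfrac12(1-s)(2-s)-V+\frac{2A}{p+1}.$$
Differentiating with (3.2), we obtain
$$
(r^su^2P_s)^{\boldsymbol\cdot}=r^su^2\Big[\tfrac12s(1-s)(2-s)+\frac{(p+3)s-2n}{p+1}\,A-2sV+C\Big]. \tag{3.3}
$$
By Lemma 2.1, $r^su^2P_s$ tends to zero as $r\to0$ and as $r\to\infty$.

We first show that the density $\sigma$ cannot drop too quickly.

**Lemma 3.1.** *At every $r>0$, with $t=2\sqrt V$,*
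$$\theta\le1+\sqrt V,\qquad \frac ST<\max\Big\{2,\ t+1-\frac1{t+3}\Big\}.$$

*Proof.* Fix $r$ and let $k=\sqrt{W(r)}$. The function $w(s)=su(s)$ satisfies $w''\le k^2w$ for $s\ge r$. Hence $(w'+kw)e^{-ks}$ is nonincreasing there. It tends to zero, so $w'+kw\ge0$. At $s=r$ this is the bound on $\theta$.

Integrating the inequality gives $u(xr)^2\ge u(r)^2x^{-2}e^{-t(x-1)}$ for $x\ge1$. Since $\Omega$ is nondecreasing,
$$
\int_1^\infty x\sigma_1(xr)\,dx\ge\sigma_1(r)\int_0^\infty\frac{e^{-y}}{t+y}\,dy\ge\sigma_1(r)\,\frac{t+3}{t^2+4t+2}.
$$
The last step is the Cauchy–Schwarz inequality. Indeed, for $q(y)=t+4-y$,
$$\int_0^\infty qe^{-y}dy=t+3,\qquad \int_0^\infty q^2(t+y)e^{-y}dy=(t+3)(t^2+4t+2).$$
Since $r^2|\phi'|$ is nondecreasing, we also have
$$\int_1^\infty x\sigma_2(xr)\,dx\ge\tfrac12\sigma_2(r). \tag{3.4}$$
The conclusion follows from (3.1), because $\lambda>0$ and $\frac{t^2+4t+2}{t+3}=t+1-\frac1{t+3}$. ∎

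We now choose the exponent that removes $A$ from (3.3). Set
$$
\gamma=\frac{2n}{p+3},\qquad \beta=2\gamma,\qquad \ell=\tfrac12\gamma(1-\gamma)(2-\gamma),\qquad \Phi=\beta V-C=(\beta-1)C+\beta T .
$$
Then
$$(r^\gamma u^2P_\gamma)^{\boldsymbol\cdot}=r^\gamma u^2(\ell-\Phi). \tag{3.5}$$
We have $6/11\le\gamma<1$, and $\ell$ decreases with $\gamma$ on this interval. Therefore
$$\beta\ge\tfrac{12}{11},\qquad 0<\ell\le\tfrac{240}{1331}<\tfrac2{11}. \tag{3.6}$$

**Proposition 3.2.** *For every solution, $\dot\Phi>0$ at each radius where $\Phi=\ell$.*

*Proof.* By (3.2), $\dot\Phi=(\beta-1)C+2\beta T-S$. At a radius where $\Phi=\ell$, this equals $\ell+\beta T-S$. Suppose that $S\ge\ell+\beta T$ there.

Put $\tau=\beta T/\ell\in\,]0,1]$ and $x=11\tau/12$. Then
$$\frac ST\ge\beta\Big(1+\frac1\tau\Big)\ge\frac{12}{11}+\frac1x>2. \tag{3.7}$$
Since $(\beta-1)C=\ell(1-\tau)$, the bounds (3.6) give
$$V=\frac{\ell(1-\tau)}{\beta-1}+\frac{\ell\tau}{\beta}\le11\,\ell\,(1-x)<2(1-x).$$
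Thus $t=2\sqrt V$ satisfies $t\le1+t^2/4<3-2x$. In particular $t<3$. As $2x+1/x\ge2\sqrt2>14/5$, we also get $t<1/x+1/5$. Hence
$$t+1-\frac1{t+3}<\frac1x+\frac15+\frac56<\frac1x+\frac{12}{11}.$$
Together with (3.7), this contradicts Lemma 3.1. ∎

**Corollary 3.3.** *$P_\gamma>0$ on $]0,\infty[$.*

*Proof.* We have $\Phi\to0$ as $r\to0$, and $\Phi\ge\beta\lambda r^2$. By Proposition 3.2, $\ell-\Phi$ changes sign exactly once, from positive to negative. By (3.5), the function $r^\gamma u^2P_\gamma$ increases from zero and then decreases to zero. ∎

The passage from this inequality to the index is a Sturm comparison, in the spirit of [11, 19].

**Proposition 3.4.** *$I_0(v)>0$ for every nonzero $v\in H^1_{\rm rad}$ with $\int u^pv=0$.*

*Proof.* The problem $-\Delta v+Wv=\nu u^nv$ in $H^1_{\rm rad}$ has discrete spectrum. Its first eigenvalue is $1$, with eigenfunction $u$. It suffices to show that the second eigenvalue $\nu$ exceeds $p$.

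Let $v$ be a second eigenfunction with $v(0)>0$. By Sturm's theorem it changes sign exactly once. Put $h=v/u$ and $F=-r^2u^2h'$. Then $F'=(\nu-1)r^2u^pv$. Thus $F(0)=F(\infty)=0$, and $F>0$ on $]0,\infty[$. Moreover $F=O(r^3)$ at zero, $F$ decays exponentially, and
$$-\Big(\frac{F'}{r^2u^{p+1}}\Big)'=(\nu-1)\frac F{r^2u^2}.$$
Now let $Z=r^{2+\gamma}u^{p+1}$, so that $Z'/(r^2u^{p+1})=r^{\gamma-1}\big(2+\gamma-(p+1)\theta\big)$. Using (3.2) and the identity $\frac{2+\gamma}{p+1}=\frac{2-\gamma}2$, we find
$$-\Big(\frac{Z'}{r^2u^{p+1}}\Big)'=(p-1)\frac Z{r^2u^2}+(p+1)\,r^{\gamma-2}P_\gamma .$$
The Wronskian
$$\frac{ZF'-FZ'}{r^2u^{p+1}}=(\nu-1)r^{2+\gamma}u^pv-r^{\gamma-1}\big(2+\gamma-(p+1)\theta\big)F$$
vanishes at zero. It also vanishes at infinity, where $0<\theta\le1+\sqrt V$. Integrating its derivative gives
$$(\nu-p)\int_0^\infty r^\gamma u^nF\,dr=(p+1)\int_0^\infty r^{\gamma-2}P_\gamma F\,dr>0.\qquad∎$$

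## 4. The Index Theorem for Radial Variations

By (2.1) and Proposition 3.4, the index of $I$ on $\mathcal K_{\rm rad}$ is at most one. To exclude a kernel we must exhibit a negative direction. Set
$$Q=\int u^{p+1},\qquad N=\int|\nabla\phi|^2=\int\Omega u^2\phi .$$

**Lemma 4.1.** *Every solution satisfies*
$$Q=\int|\nabla u|^2+Wu^2,\qquad 3N\le cQ,\qquad f_a(z)\ge\frac{2(p-2)}{3(p+1)}\,Q .$$

*Proof.* The first identity comes from testing the first equation with $u$. Integrating (3.3) with $s=1$ gives $cQ=\int(2W+rW')u^2$. Since $W'=2\Omega\phi'$ and $\Omega u^2=-\Delta\phi$,
$$\int rW'u^2dx=-2\int r\phi'\,\Delta\phi\,dx=-N .$$
Lemma 2.1 gives $\int Wu^2\ge2N$, so $cQ\ge3N$. The last inequality follows from $f_a(z)=\frac{p-1}{2(p+1)}Q-\frac N2$. ∎

**Theorem 4.2.** *For every solution, $I$ is nondegenerate on $\mathcal K_{\rm rad}$ and has index one there. The Hessian of $f_a$ on $\mathcal H_{\rm rad}$ is an isomorphism.*

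*Proof.* Let $X_0=(u,\chi)\in\mathcal K_{\rm rad}$. Then
$$\|\chi\|_*^2=2\int\Omega u^2\chi=2\int\nabla\phi\cdot\nabla\chi\le2\sqrt N\,\|\chi\|_* .$$
Also $I_0(u)=-nQ$. By (2.1) and Lemma 4.1,
$$I(X_0,X_0)\le-nQ+4N\le\big(-\tfrac32+\tfrac{20}{21}\big)Q<0 .$$
On the other hand, $I$ is positive definite on a hyperplane of $\mathcal K_{\rm rad}$. So there is no plane on which $I\le0$, and the index is one. A nonzero element of the kernel would span such a plane with $X_0$, so the kernel is trivial. The last assertion follows from Proposition 2.2 and the Fredholm alternative. ∎

## 5. The Global Count of Radial Solutions

Theorem 4.2 holds for all solutions and all $a\ge0$. We can therefore follow each solution back to $a=0$, provided that we have compactness.

**Lemma 5.1.** *Let $z_k$ be solutions with parameters $a_k\to a$ and with bounded actions. Then a subsequence converges in $\mathcal H$ to a solution with parameter $a$.*

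*Proof.* By Lemma 4.1, the sequence is bounded in $\mathcal H$. By Strauss's compactness lemma [20], we may assume that $u_k\to u$ in $L^s$ for $2<s<6$. We may also assume that $u_k$ and $\phi_k$ converge almost everywhere.

Since $0\le\Omega_k\le a_k$, the functions $\Omega_ku_k^2$ converge in $L^{6/5}$. Hence $\phi_k$ converges in $D^{1,2}$. Then $(a_k+\Omega_k)\phi_ku_k$ converges in $L^2$, while $u_k^p$ converges in $L^{(p+1)/p}$. The first equation now gives convergence of $u_k$ in $H^1$.

The limit is nonzero, because $\min(1,\lambda)\|u_k\|_{H^1}^2\le\int u_k^{p+1}\le\mathrm{const}\,\|u_k\|_{H^1}^{p+1}$. ∎

**Theorem 5.2.** *Let $5/2\le p<5$, $\lambda>0$ and $a,b\ge0$. Then (1.1) has exactly one radial solution $(u,\phi)\in H^1\times D^{1,2}$ with $u>0$. It is a $C^1$ function of the parameters $\lambda$ and $a$.*

*Proof.* By Theorem 4.2 and the implicit function theorem, each solution lies on a locally unique $C^1$ curve $a\mapsto z_a$ of solutions. Along this curve $\frac{d}{da}f_a(z_a)=\int\phi u^2$. Since $W\ge a\phi$, Lemma 4.1 gives, for $a>0$,
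$$0\le\frac d{da}f_a(z_a)\le\frac Qa\le\frac{3(p+1)}{2(p-2)}\,\frac{f_a(z_a)}a .$$
So the action stays bounded when $a$ decreases. By Gronwall's lemma, it also stays bounded when $a$ increases to a finite value. By Lemma 5.1 and local uniqueness, the curve extends to all of $[0,\infty[$.

Two such curves agree on an open and closed set of parameters. For $a=0$ we have $\phi=0$ and $-\Delta u+\lambda u=u^p$. This equation has exactly one positive radial solution in $H^1(\mathbb R^3)$ when $1<p<5$ [12, 20]. Hence there is exactly one curve. The dependence on $\lambda$ also follows from the implicit function theorem. ∎

## 6. The Index Theorem for Nonradial Variations

To treat the higher spherical harmonics we need two bounds on the shape of $u$. Besides $P_1$, we consider
$$D=\dot\theta-2\theta=\theta^2-3\theta+A-V .$$
By (3.2) and (3.3),
$$
\begin{aligned}
(ru^2P_1)^{\boldsymbol\cdot}&=ru^2\Psi,&\qquad \Psi&=cA-V-T,\\
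(ru^2D)^{\boldsymbol\cdot}&=ru^2\Sigma,& \Sigma&=2\theta^2-n\theta A+C .
\end{aligned}\tag{6.1}
$$
Both $ru^2P_1$ and $ru^2D$ vanish at zero and at infinity. The functions $\Psi/r^2$ and $\Sigma/r^4$ extend to $r=0$, and they are jointly continuous in $(a,r)$.

**Lemma 6.1.** *Suppose that $P_1\ge0$ and $D\le0$ on $]0,\infty[$. Then both inequalities are strict. Moreover $\Psi/r^2>0$ and $\Sigma/r^4<0$ at $r=0$.*

*Proof.* We have $\dot\theta=P_1+\frac n{p+1}A>0$, so $\theta$ is positive and increasing. Since $D\le0$, the function $\theta/r^2$ is nonincreasing. Fix $r$ and write $\theta=\theta(r)$. For every $0<\rho\le r$ we obtain
$$
\frac{u(x\rho)^2}{u(\rho)^2}\ge e^{-\theta(x^2-1)}\quad(x\ge1),\qquad \frac{u(x\rho)^2}{u(\rho)^2}\le x^{-2\theta}\quad(x\le1).
$$
Recall that $\Omega$ is nondecreasing and that $|\phi'(r)|=r\int_0^1\tau^2(\Omega u^2)(\tau r)\,d\tau$. It follows that
$$
\begin{aligned}
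\sigma_1(xr)&\ge\sigma_1(r)e^{-\theta(x^2-1)},&\quad \sigma_2(xr)&\ge\sigma_2(r)\,x^2e^{-2\theta(x^2-1)}&&(x\ge1),\\
\sigma_1(xr)&\le\sigma_1(r)x^{-2\theta},& \sigma_2(xr)&\le\sigma_2(r)\,x^{2-4\theta}&&(x\le1).
\end{aligned}
$$
Inserting these bounds and (3.4) into (3.1) gives
$$
2\theta T>S\min\Big\{1,\ \max\Big(\theta,\ \frac12+\frac1{4\theta}\Big)\Big\},\qquad\text{and}\qquad C\le\frac S{3-2\theta}\ \text{ if }\theta\le1. \tag{6.2}
$$

We claim that
$$n\theta\,(C+2T)>C+S. \tag{6.3}$$
There are three cases, in each of which we use (6.2).

- If $n\theta\ge1$, then $2n\theta T>n\min(1,\theta)S\ge S$.
- If $n\theta<1$ and $\theta\le\frac12$, then $2n\theta T>\frac32S$ and $(1-n\theta)C\le\frac13S$.
- If $n\theta<1$ and $\theta>\frac12$, then $\theta<\frac23$. Hence $2n\theta T>\frac{21}{16}S$ and $(1-n\theta)C\le\frac3{20}S$.

This proves (6.3). By (3.2), inequality (6.3) says that $(V+T)/A$ has positive derivative. So $\Psi/A$ is strictly decreasing. As $ru^2P_1$ vanishes at both ends, $\Psi/A$ is positive at $r=0$, and $P_1>0$ on $]0,\infty[$.

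Suppose next that $D=0$ at some radius. This radius is a maximum point of $ru^2D$, so $\Sigma=0$ and $\dot\Sigma\le0$ there. Substituting $A=C+T+3\theta-\theta^2$ into $\Sigma=0$ gives
$$(1-n\theta)\,C=n\theta T+\theta^2(3n-2-n\theta). \tag{6.4}$$
If $n\theta<1$, the bounds in the last two cases above show that the left side is at most $\frac13S$, while the right side exceeds $\frac{21}{32}S$. This is impossible.

Hence $n\theta\ge1$. Then (6.4) forces $n\theta>3n-2\ge\frac52$ and $C\le\theta^2$. Using $\dot\theta=2\theta$ and $n\theta A=2\theta^2+C$, we compute
$$\dot\Sigma=2n\theta^3+(n\theta-3)C+S\ge5\theta^2-\tfrac12C>0,$$
a contradiction. So $D<0$ on $]0,\infty[$.

Finally, let $y=\lim_{r\to0}\theta/r^2$, which is positive. By (3.2), $u(0)^n=3y+W(0)$. By (6.2), $\sigma(0)\le2yW(0)$. Therefore
$$\lim_{r\to0}\frac{\Sigma}{r^4}=2y^2-ny\big(3y+W(0)\big)+\frac{\sigma(0)}3<0.\qquad∎$$

**Proposition 6.2.** *For every $a\ge0$, the solution satisfies*
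$$u'<0,\qquad \dot\theta\le2\theta,\qquad V\le\theta^2+\tfrac53\theta\qquad\text{on }]0,\infty[ .$$

*Proof.* Let $J$ be the set of parameters $a\ge0$ for which $P_1\ge0$ and $D\le0$ everywhere. By Theorem 5.2, $J$ is closed.

We check that $0\in J$. For $a=0$ we have $W=\lambda$ and $C=0$, and $u$ is strictly decreasing [12]. So $\Psi=r^2(cu^n-2\lambda)$ changes sign once, and $P_1>0$. Suppose that $D>0$ somewhere. On a component of $\{D>0\}$ the function $\theta/r^2$ increases, and hence so does
$$\frac{\Sigma}{r^2\theta}=\frac{2\theta}{r^2}-nu^n .$$
But $ru^2D$ vanishes at both ends of the component. By (6.1), $\Sigma$ would have to be positive at some point and negative at a later one. This is a contradiction.

We now show that $J$ is open. Let $a\in J$, and consider parameters close to $a$.

- By Lemma 6.1 and continuity, $\Psi>0$ and $\Sigma<0$ on a fixed interval $]0,\delta]$. Hence $P_1>0$ and $D<0$ there.
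- These two inequalities also persist on any fixed compact interval $[\delta,L]$.
- The decay of $u$ is uniform and $V\ge\lambda r^2$. So $\Psi<0$ on $[L,\infty[$ for large $L$, and $P_1>0$ there too.

Thus $\theta$ is increasing for all parameters close to $a$. The value $\theta(1)$ stays bounded away from zero, so for $L$ large we also have $nA<2\theta(1)\le2\theta$ on $[L,\infty[$. There $\Sigma>0$, and hence $D<0$. So $J$ is open, and $J=[0,\infty[$.

As in Lemma 6.1, $P_1\ge0$ gives $\theta>0$, that is, $u'<0$. The inequality $D\le0$ is $\dot\theta\le2\theta$. Eliminating $A$ between $P_1\ge0$ and $D\le0$ gives $V\le\theta^2+\frac{5-p}{p-1}\theta\le\theta^2+\frac53\theta$. ∎

We can now state the full index theorem.

**Theorem 6.3.** *Let $5/2\le p<5$, $\lambda>0$ and $a,b\ge0$, and let $(u,\phi)$ be the positive radial solution of (1.1). Then $I$ has index one on $\mathcal K$, and*
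$$\mathrm{Ker}(I)=\mathrm{span}\big\{(\partial_iu,\partial_i\phi):\ i=1,2,3\big\}.$$

*Proof.* Decompose $\mathcal K$ according to an orthonormal basis of spherical harmonics. The summands are $I$-orthogonal. By (2.1), on a summand of degree $j$ the form $I$ dominates the quadratic form, in $L^2(r^2dr)$, of the operator
$$L_j=-\frac{d^2}{dr^2}-\frac2r\frac d{dr}+\frac{j(j+1)}{r^2}+W-pu^n .$$
The case $j=0$ is Theorem 4.2.

Let $j=1$. Since $L_1\ge L_0$, Proposition 3.4 shows that $I$ is positive definite on a hyperplane of each of the three summands. Each summand also contains a translation $(\partial_iu,\partial_i\phi)$, which lies in the kernel. So $I$ is nonnegative on the summand, and its kernel there is one-dimensional.

Let $j\ge2$, and put $U=-u'=\theta u/r>0$. Differentiating the first equation gives $L_1U=W'u$. For $\xi=r^{1/2}U$ we deduce
$$\frac{r^2L_2\xi}{\xi}=\theta+\frac{17}4-\frac{\dot\theta}\theta-\frac C\theta\ \ge\ \frac94-\frac53=\frac7{12},$$
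where we used $C\le V$ and Proposition 6.2. For $v\in C_c^\infty(]0,\infty[)$, Picone's identity then yields
$$\int_0^\infty v\,L_jv\;r^2dr\ge\frac7{12}\int_0^\infty v^2dr .$$
By density, $I$ is positive definite on these summands. Proposition 2.2 identifies the kernel on $\mathcal K$ with the kernel on $\mathcal H$. ∎

## 7. The Two Physical Models

In this section $5/2\le p<5$, as before.

**Example 7.1.** Let $0<\omega<m$ and $e>0$. The Klein–Gordon–Maxwell system
$$-\Delta u+\big[m^2-(\omega-e\phi)^2\big]u=u^p,\qquad -\Delta\phi=e(\omega-e\phi)u^2$$
is (1.1) with $\lambda=m^2-\omega^2$, $a=e\omega$ and $b=e^2$. It therefore has exactly one positive radial solution, and this solution is nondegenerate.

**Example 7.2.** Let $\lambda,\kappa>0$. The Schrödinger–Poisson system
$$-\Delta u+\lambda u+\kappa\psi u=u^p,\qquad -\Delta\psi=u^2$$
is (1.1) with $b=0$, $\kappa=2a^2$ and $\phi=a\psi$. So the positive radial solution of [18] is unique, strictly decreasing and nondegenerate. We denote it by $u_\lambda$.

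The index theorem also applies to the problem with prescribed mass studied in [2].

**Corollary 7.3.** *In Example 7.2, $\frac d{d\lambda}\int u_\lambda^2<0$. Hence, for fixed $\kappa$, a given mass is attained by at most one positive radial solution with $\lambda>0$.*

*Proof.* Consider the curve $z_t=\big(t^{3/2}u(tx),\,t\phi(tx)\big)$, which preserves Gauss's law and the mass. With $K=\int|\nabla u|^2$ and $\eta=3n/2>2$,
$$f_a(z_t)=\frac{t^2}2K+\frac t2N-\frac{t^\eta}{p+1}Q+\text{const}.$$
The first derivative vanishes at $t=1$. So the tangent vector $X=(v,\chi)\in\mathcal K_{\rm rad}$ satisfies
$$I(X,X)=K-(\eta-1)\Big(K+\frac N2\Big)<0,\qquad \int uv=0.$$
Let $X_1=(\partial_\lambda u,\partial_\lambda\phi)\in\mathcal K_{\rm rad}$. Differentiating the equations gives $I\big(X_1,(v_1,\chi_1)\big)=-\int uv_1$ for all $(v_1,\chi_1)\in\mathcal H$. Thus $X_1$ is nonzero and $I$-orthogonal to $X$. By Theorem 4.2, $-\int u\,\partial_\lambda u=I(X_1,X_1)>0$. ∎

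Three questions remain open.

1. Does uniqueness persist for $2\le p<5/2$? For $b=0$ it fails when $1<p<2$ [18]. Our estimates in Proposition 3.2 use $p\ge5/2$, and for $p<7/3$ the coefficient $\beta-1$ in $\Phi$ becomes negative.
2. Does uniqueness hold in the limit case $\lambda=0$, studied in [1, 17]?
3. Is the solution of Theorem 5.2 the one of least action among all nontrivial critical points, radial or not? Theorem 6.3 shows only that it has the index expected of such a solution.
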